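\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,amscd}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\N}{\mathcal N}
\newcommand{\V}{\mathcal V}
\renewcommand{\O}{\mathcal O}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fU}{\mathfrak U}
\newcommand{\CC}{\mathbb C}
\newcommand{\IP}{\mathbb P}
\newcommand{\ox}{\otimes}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Quot}{\mathrm{Quot}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ctop}{c_{\mathrm{top}}}

\begin{document}

\title{Stable maps and compactified moduli spaces of bundles on curves}
\author{Claude}
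\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, up to a fibration in projective spaces, the stable loci of Caporaso's compactified Jacobians and of their higher rank analogues are spaces of stable maps, and that those of Pandharipande's compactifications are the corresponding spaces of quotients. It follows that, in every rank, the intersection theory of these compactifications over the moduli stack of stable curves is part of the Gromov--Witten theory of a Grassmannian. We deduce that their tautological classes push forward to tautological classes. When all semistable sheaves are stable, we also show that the Chow motive of the smooth compactification is built from those of moduli spaces of pointed stable curves.
\end{abstract}

\section{Introduction}

There are two classical ways of completing the moduli space of vector bundles on a nodal curve. One may keep the curve and admit torsion-free sheaves, as Seshadri \cite{Se} did. Or one may keep the sheaves locally free and insert chains of rational curves at the nodes, as Gieseker \cite{Gi} did in rank 2, and Nagaraj and Seshadri \cite{NS} in any rank. Over the moduli space of stable curves, the first construction is due to Pandharipande \cite{P}. The second is due to Caporaso \cite{C} in rank 1 and to Schmitt \cite{Sch} in general.

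Taking direct images gives a map $\Phi$ from the second compactification to the first. Esteves and Pacini \cite{EP} studied direct images of invertible sheaves for chains of any length, and proved that in rank 1 the map $\Phi$ is an isomorphism of functors. In higher rank it is only birational.

Once the spaces exist, one wants to compute on them. For a fixed smooth curve the intersection numbers were predicted by Witten and established by Jeffrey and Kirwan \cite{JK}. Marian \cite{Ma} and Marian and Oprea \cite{MO} recovered them from Quot schemes of trivial bundles of large rank. When the curve varies, the numbers become cycle classes on $\Mb_{g,n}$. In rank 1, Bae, Molcho and Pixton \cite{BMP} computed a large family of these classes; see also \cite{PPSW}. There are $K$-theoretic invariants as well, due to Frenkel, Teleman and Tolland \cite{FTT} in rank 1 and to Halpern-Leistner and Herrero \cite{HH} in any rank. We know of no computation of the cycle classes over $\Mb_{g,n}$ in higher rank. The method of Marian and Oprea does not carry over directly, since the usual obstruction theory of the Quot scheme need not be perfect on a nodal curve.

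Here we compare the two compactifications with a third moduli problem, that of stable maps. Let $\V$ be a general vector bundle of very large rank and suitable degree on a stable curve. Theorem~\ref{iso} says that every stable map which is a section of the Grassmann bundle of $\V$, in the relevant class, is a semistable bundle in Gieseker's sense. Thus the Kontsevich space is smooth, and it maps to the Quot scheme of $\V$ by a base change of $\Phi$. Over the stable loci, the two spaces are fibrations in projective spaces over the two compactifications.

A general $\V$ cannot be chosen over all of $\Mb_{g,n}$, but virtual classes do not notice this. Let $\pi\colon G\to\Mb_{g,n}$ be the compactification by bundles, and suppose that all semistable sheaves are stable. Our main result, Theorem~\ref{main}, is the formula
\[
\pi_*\beta=\epsilon_*\Big(\alpha\,h^{m-1}\,\ctop(\N)^u\cap[\Mb_{g,n}(\Gr,d)]^{\vir}\Big).
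\]
It holds for \emph{every} class $\beta$ on $G$. Here $\Gr$ is an ordinary Grassmannian, $\epsilon$ is the forgetful map, $\alpha$ is any extension of $\beta$ to the stack of bundles, and $h$ and $\N$ are an explicit divisor class and an explicit vector bundle. For $g\geq2$ the same formula holds for Pandharipande's spaces in every rank and degree, strictly semistable sheaves included.

The right-hand side has a torus action, which the left-hand side lacks. Localization thus expresses $\pi_*\beta$ as a finite sum over graphs. We conclude that tautological classes push forward to tautological classes (Theorem~\ref{taut}), and that the motive of $G$ is a summand of a sum of twisted motives of products of spaces $\Mb_{g',n'}$ (Theorem~\ref{mot}). The graph sum depends on auxiliary integers, and we do not reduce it to a closed formula like Witten's.

Several ideas are borrowed. Passing to quotients of a trivial bundle of large rank goes back to \cite{BDW}, \cite{Ma} and \cite{MO}. Popa and Roth \cite{PR} compared stable maps with Quot schemes on a smooth curve. That a general bundle of large rank detects semistability is the principle behind the theta functions of Faltings \cite{F} and Esteves \cite{E}. Our presentation of $\V$ is that of \'Alvarez-C\'onsul and King \cite{AK}, and our estimates are of the kind used by Simpson \cite{Si}. The new point is that a single dimension count removes all the unwanted stable maps, uniformly over $\Mb_{g,n}$, so that no walls have to be crossed.

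Section~\ref{s2} introduces the moduli stacks. In Section~\ref{s3} we construct $\V$ and study its quotients. Section~\ref{s4} contains the comparison of functors, and Section~\ref{s5} the comparison of classes. The two applications are given in Section~\ref{s6}.

\section{Sheaves and bundles}\label{s2}

\subsection{Sheaves}

We work over $\CC$. Points are complex points, and Chow groups and cohomology have rational coefficients. Fix $g$ and $n$ with $2g-2+n>0$. Put $S:=\Mb_{g,n}$ and let $f\colon X\to S$ be the universal curve. Fix an $f$-ample invertible sheaf $\A$ on $X$.

For a coherent sheaf $\J$ on a fiber $C$ of $f$, put
\[
\rho(\J):=\chi(\J\ox\A)-\chi(\J)=\sum_i r_i\deg(\A|_{C_i}),
\]
where $r_i$ is the generic rank of $\J$ on the component $C_i$. The function $\rho$ is additive, and is positive unless $\J$ has finite support.

Fix integers $r\geq1$ and $e$. A sheaf $\I$ on $C$ has \emph{type $(r,e)$} if all its generic ranks are $r$ and $\chi(\I)=e$. Then $\rho(\I)$ equals $R:=r\deg(\A|_C)$. Such a sheaf is \emph{semistable} if
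\[
R\,\chi(\J)\leq e\,\rho(\J)\quad\text{for every subsheaf }\J\subseteq\I,
\]
and \emph{stable} if, in addition, equality holds only for $\J=0$ and $\J=\I$. A semistable sheaf is torsion-free. If $e$ and $R$ are coprime, it is stable.

Let $\fU$ be the stack over $S$ of semistable sheaves of type $(r,e)$, and $U$ its relative moduli space, which is projective over $S$ by \cite{Si}. For $n=0$ and $\A=\omega_f$, the coarse space of $U$ is Pandharipande's. In rank 1, stability with respect to a vector bundle $\mathcal E$ on $X$, as in \cite{EP}, is also included: twist $\mathcal E$ until $\det\mathcal E^\vee$ is $f$-ample, and take this determinant for $\A$.

\subsection{Bundles}

Let $\fB$ be the stack of pairs $(Y,\F)$, where $Y$ is a connected, nodal, $n$-pointed projective curve of genus $g$, and $\F$ is a locally free sheaf on $Y$ of rank $r$ with $\chi(\F)=e$. It is smooth of dimension $3g-3+n+r^2(g-1)$, and its stabilizers are affine. We write $p$ for the projection from its universal curve.

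Stabilization defines a map $\fB\to S$ and a contraction $\psi\colon Y\to C$ onto a fiber of $f$, with $R\psi_*\O_Y=\O_C$. Following \cite{EP}, we call $\psi$ a \emph{semistable modification} if $Y$ arises from $C$ by replacing some nodes with chains of rational curves. We call $(Y,\F)$ a \emph{Gieseker bundle} if $\psi$ is a semistable modification, the evaluation map $\psi^*\psi_*\F\to\F$ is surjective, $\F$ has positive degree on each contracted component, and $\psi_*\F$ is torsion-free. It is \emph{(semi)stable} if $\psi_*\F$ is.

\begin{Lem}\label{shape}
Let $(Y,\F)$ be a point of $\fB$ for which $\psi^*\psi_*\F\to\F$ is surjective.
\begin{enumerate}
\item We have $R^1\psi_*\F=0$, and $\psi_*\F$ has type $(r,e)$.
\item Suppose that $\psi_*\F$ is torsion-free, and that $\F$ has positive degree on each smooth rational component with fewer than three special points. Then $(Y,\F)$ is a Gieseker bundle.
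\end{enumerate}
\end{Lem}

\begin{proof}
Locally over $C$, the sheaf $\F$ is a quotient of a free sheaf. Since $R^1\psi_*\O_Y=0$ and the fibers of $\psi$ have dimension at most 1, we get Statement~1.

A positive-dimensional fiber $E$ of $\psi$ is a tree of rational curves. Over a node, $E$ meets the rest of $Y$ at two points and has no markings. Over a smooth point, it meets the rest at one point and has at most one marking.

Suppose that a subtree $T\subseteq E$ meets $\overline{Y-T}$ at a single point $q$. If $T$ has $j$ components, they carry at most $2j$ special points altogether, so one of them has fewer than three. As $\F|_T$ is globally generated, it follows that $\deg(\F|_T)>0$. Hence $\chi(\F|_T(-q))>0$. A nonzero section of $\F|_T(-q)$ extends by zero to $Y$ and gives torsion in $\psi_*\F$, a contradiction. So there is no such $T$. Therefore $E$ lies over a node and is a chain joining its two branches. Each component of the chain has two special points, so $\F$ has positive degree on it.
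\end{proof}

Near a point as in Lemma~\ref{shape}, the direct image under $\psi$ of the universal bundle is flat over $\fB$ and its formation commutes with base change; see \cite{Kn}, Cor.~1.5, or the proof of \cite{EP}, Thm.~3.1. There, surjectivity of the evaluation map, $\psi$-ampleness of $\det\F$ and semistability of $\psi_*\F$ are open conditions. By Lemma~\ref{shape}, the semistable Gieseker bundles thus form an open substack $\fG\subseteq\fB$, with a map
\[
\Phi\colon\fG\longrightarrow\fU,\qquad(Y,\F)\longmapsto(C,\psi_*\F).
\]
Let $G$ be the rigidification of $\fG$ by scalar automorphisms. We denote by $G^s$ and $U^s$ the stable loci, and by $\pi$ the maps from $G$ and $U$ to $S$.

Tensoring with $\A$ identifies the stacks of type $(r,e)$ with those of type $(r,e+R)$. So we assume from now on that
\begin{equation}\label{big}
e>gR.
\end{equation}

\section{General bundles}\label{s3}

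Fix an integer $c\geq\dim S$. We choose three positive integers $l$, $b$ and $t$, in this order.

First, let $c_1$ bound the dimensions of the Quot schemes of quotients of $\O_C^e$ of type $(r,e)$, for all fibers $C$. Choose $l$ with $le>c+c_1$, and put
\[
m:=le,\qquad k:=m+1.
\]

Second, consider all surjections $\O_C^w\to\J$ with $w\leq ke$ and $h^0(\J)\leq ke$. For these, $h^1(\J)\leq gke$ and $\rho(\J)\leq ke\,\rho(\O_C)$. So they are parameterized by finitely many relative Quot schemes. Let $c_2$ bound the dimensions of their fibers over $S$. By Serre vanishing we may choose $b>gke^2$ such that $\B:=\A^{\ox b}$ is globally generated on each $C$, with $H^1(C,\B)=0$, and such that $H^1(\mathcal K\ox\B)=0$ for the kernel $\mathcal K$ of each of these surjections.

Third, choose $t>c+c_2+mk$, and put
\[
u:=te,\qquad v:=t(e+bR)+l.
\]
Notice that
\begin{equation}\label{m}
ve-u(e+bR)=m.
\end{equation}

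A surjection $\O_C^v\to\J$ factors through $\O_C^w$, where $w\leq h^0(\J)$ is the dimension of the image of $\CC^v$ in $H^0(\J)$. So, by the choice of $b$, if $h^0(\J)\leq ke$ then
\begin{equation}\label{onto}
H^0(C,\B)^v\to H^0(\J\ox\B)\text{ is onto, and }h^0(\J\ox\B)=\chi(\J)+b\rho(\J).
\end{equation}

Let $H\to S$ be the total space of the vector bundle $(f_*\B)^{uv}$. A point of $H$ is a fiber $C$ with a map
\[
\phi\colon(\B^{-1}|_C)^u\longrightarrow\O_C^v.
\]
Let $\V$ be its cokernel. We call a sheaf $\J$ on $C$ \emph{small} if
\[
\rho(\J)\leq kR\quad\text{and}\quad R\,h^0(\J)<e\,\rho(\J).
\]

\begin{Prop}\label{gen}
There is an open substack $H^\circ\subseteq H$, whose complement has codimension greater than $c$, at whose points:
\begin{enumerate}
\item $\phi$ is injective at every point of $C$, so that $\V$ is locally free;
\item $\V$ has no small quotient;
\item $\V$ has no quotient $\I^{\oplus k}$ with $\I$ of type $(r,e)$ and $h^0(\I)=e$.
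\end{enumerate}
\end{Prop}

\begin{proof}
We show that each property fails on a constructible set which has codimension greater than $c$ in every fiber of $H\to S$. We then remove the closures of these sets.

Since $\B$ is globally generated, injectivity at a given point of $C$ fails in codimension $v-u+1$. So Property~1 fails in codimension at least $v-u\geq t>c$.

Let $\J$ be a small quotient of $\V$, and put $z:=h^0(\J)$. Then $z<ke$. The surjection $\O_C^v\to\J$ is given by a point of one of the Quot schemes above and a linear map $\CC^v\to\CC^w$ with $w\leq z$. Thus it depends on at most $c_2+vz$ parameters. By \eqref{onto}, requiring that its composition with $\phi$ vanish imposes $u(\chi(\J)+b\rho(\J))$ independent linear conditions on $\phi$. Now,
\begin{align*}
u\big(\chi(\J)+b\rho(\J)\big)-vz
&=t\Big(b\big(e\rho(\J)-Rz\big)-e\,h^1(\J)\Big)-lz\\
&\geq t(b-gke^2)-mk\\
&\geq t-mk.
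\end{align*}
So Property~2 fails in codimension at least $t-mk-c_2>c$.

Finally, a sheaf $\I$ as in Property~3 is a quotient of $\O_C^e$, so it depends on at most $c_1$ parameters. A surjection $\O_C^v\to\I^{\oplus k}$ consists of $k$ independent elements of $\Hom(\O_C^v,\I)\cong\CC^{ve}$. Whether it annihilates the image of $\phi$ depends only on their span, which varies in $k(ve-k)$ parameters. By \eqref{onto}, each span imposes $uk(e+bR)$ independent conditions. By \eqref{m}, Property~3 fails in codimension at least
\[
uk(e+bR)-k(ve-k)-c_1=k(k-m)-c_1=k-c_1>c.\qedhere
\]
\end{proof}

Since $c\geq\dim S$, the smooth map $H^\circ\to S$ is surjective.

\begin{Prop}\label{quot}
Let $(C,\phi)$ be a point of $H^\circ$ and $\I$ a coherent sheaf on $C$ of type $(r,e)$.
\begin{enumerate}
\item If a map $\V\to\I$ is surjective at the generic points of $C$, then it is surjective, $\I$ is semistable and $h^1(\I)=0$.
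\item If $\I$ is stable, then every nonzero map $\V\to\I$ is surjective. Furthermore, $h^0(\V^\vee\ox\I)=m$ and $h^1(\V^\vee\ox\I)=0$.
\end{enumerate}
\end{Prop}

\begin{proof}
{\it Claim:} Every quotient $\J$ of $\V$ with $\rho(\J)\leq kR$ satisfies $h^1(\J)=0$ and $R\,\chi(\J)\geq e\,\rho(\J)$.

If $h^1(\J)\neq0$, duality gives a nonzero map $\J\to\omega_C$. Its image $\J'$ has $1\leq\rho(\J')\leq kR$ and $h^0(\J')\leq g$. By \eqref{big}, $\J'$ is small, which is impossible. So $h^0(\J)=\chi(\J)$, and the inequality says that $\J$ is not small. This proves the claim.

In Statement~1, the image $\J$ has $\rho(\J)=R$, whence $\chi(\J)\geq e$. As $\I/\J$ has finite length, $\J=\I$. Now the claim applies to every quotient of $\I$, and by additivity it gives the inequalities that define semistability.

For Statement~2, let $s_1,\dots,s_j\in\Hom(\V,\I)$ be linearly independent, with $1\leq j\leq k$. Let $\J$ be the image of the resulting map $\V\to\I^{\oplus j}$. By the claim and the semistability of $\I^{\oplus j}$, the sheaf $\J$ has the same slope as $\I$. Since $\I$ is a simple object of the abelian category of semistable sheaves of that slope, $\J=\I\ox L$ for a subspace $L\subseteq\CC^j$. Independence of the $s_i$ forces $L=\CC^j$. For $j=1$, this is the first assertion.

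By \eqref{m} we have $\chi(\V^\vee\ox\I)=m>0$. So a surjection $\V\to\I$ exists, and $h^0(\I)=e$. If $h^0(\V^\vee\ox\I)>m$, the case $j=k$ contradicts Property~3 of Proposition~\ref{gen}.
\end{proof}

\section{Stable maps and quotients}\label{s4}

Let $\Gr$ be the Grassmannian of rank-$r$ quotients of $\CC^v$. Put $d:=e+r(g-1)$ and
\[
Q:=\Mb_{g,n}(\Gr,d).
\]
A point of $Q$ is a point $(Y,\F)$ of $\fB$ with a surjection $s\colon\O_Y^v\to\F$, such that $\F$ has positive degree on each smooth rational component with fewer than three special points. The forgetful map $\epsilon\colon Q\to S$ is proper.

The group $H^1(Y,\F\ox\psi^*\B)$ is a quotient of $H^1(C,\B)^v=0$. So
\[
\N:=p_*(\F\ox\psi^*\B)
\]
is a vector bundle on $Q$ of rank $e+bR$. The composition $s\circ\psi^*\phi$ defines a section $\sigma$ of $\N^{\oplus u}$ on $Q\times_SH$. Let $Z$ be its zero locus in $Q\times_SH^\circ$. It is proper over $H^\circ$, and parameterizes the stable maps for which $s$ factors through $\psi^*\V$. In other words, $Z$ is the relative Kontsevich space of sections of the Grassmann bundle of $\V$.

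Let $\Quot\to H^\circ$ be the relative Quot scheme of quotients of $\V$ of type $(r,e)$. By a \emph{$\IP^{m-1}$-fibration} we mean a smooth, proper, representable map whose geometric fibers are projective spaces of dimension $m-1$.

\begin{Thm}\label{iso}
With the notation above:
\begin{enumerate}
\item The sheaves parameterized by $\Quot$ are semistable, and the pairs $(Y,\F)$ parameterized by $Z$ are semistable Gieseker bundles. Direct image gives a Cartesian diagram
\[
\begin{CD}
Z @>>> \Quot\\
@VVV @VVV\\
\fG @>\Phi>> \fU.
\end{CD}
\]
\item Along $Z$, the stable maps are unobstructed and $\sigma$ is transverse to the zero section. The map $Z\to\fB$ is smooth.
\item Over the stable loci, the maps $Z\to G\times_SH^\circ$ and $\Quot\to U\times_SH^\circ$ are $\IP^{m-1}$-fibrations.
\end{enumerate}
\end{Thm}

\begin{proof}
The assertion on $\Quot$ in Statement~1 is part of Proposition~\ref{quot}. At a point of $Z$, the sheaf $\F$ is globally generated, so $\psi_*\F$ has type $(r,e)$ by Lemma~\ref{shape}. The map $\V\to\psi_*\F$ adjoint to $s$ is generically surjective, because $\psi$ is an isomorphism over a dense open set. By Proposition~\ref{quot}, this map is surjective and $\psi_*\F$ is semistable, hence torsion-free. By Lemma~\ref{shape} again, $(Y,\F)$ is a Gieseker bundle. As $\fG$ is open in $\fB$, we get a map $Z\to\fG$.

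For a family in $\fG\times_SH^\circ$, adjunction identifies maps $\psi^*\V\to\F$ with maps $\V\to\psi_*\F$. Surjectivity of either can be checked on fibers, since $\psi_*\F$ commutes with base change. We have just seen that the second is surjective if the first is. Conversely, if the second is surjective, so is the first, by surjectivity of the evaluation map. The resulting map to $\Gr$ is stable, because $\F$ has positive degree on the components contracted by $\psi$. This proves Statement~1.

Let $Q'\subseteq Q$ be the open substack where $H^1(Y,\F)=0$ and the map $H^0(C,\B)^v\to H^0(Y,\F\ox\psi^*\B)$ is onto. By Proposition~\ref{quot} and \eqref{onto}, $Z$ lies over $Q'$. The pullback of the tangent bundle of $\Gr$ is a quotient of $\F^{\oplus v}$, so the maps in $Q'$ are unobstructed. Also, $Q'$ is open in the total space of $(p_*\F)^{\oplus v}$, a vector bundle over an open substack of $\fB$. Over $Q'$, the section $\sigma$ is a surjective linear map of vector bundles $Q'\times_SH\to\N^{\oplus u}$, and $Z$ is open in its kernel. Statement~2 follows.

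For a stable Gieseker bundle, $H^i(Y,\psi^*\V^\vee\ox\F)=H^i(C,\V^\vee\ox\psi_*\F)$. By Proposition~\ref{quot}, the sheaf $p_*(\psi^*\V^\vee\ox\F)$ is thus locally free of rank $m$ on the stable locus of $\fG\times_SH^\circ$, and commutes with base change. By the same proposition and Statement~1, over this locus $Z$ is the complement of its zero section. The scalar automorphisms of $\F$ act on it with weight 1. So the map from $Z$ to the rigidification is a $\IP^{m-1}$-fibration. For $\Quot$, argue likewise with $f_*(\V^\vee\ox\I)$.
\end{proof}

The following is due to Schmitt \cite{Sch} for the canonical polarization. We include a proof, as we need it for every $\A$.

\begin{Cor}\label{proper}
If all semistable sheaves of type $(r,e)$ are stable, then $G$ is a smooth, proper Deligne--Mumford stack.
\end{Cor}

\begin{proof}
The stack $G$ is smooth because $\fB$ is. Put $G':=G\times_SH^\circ$. The map $Z\to G'$ is smooth, proper and surjective, and $Z$ is proper over $H^\circ$. So $G'$ is of finite type and universally closed over $H^\circ$. The pullback of its diagonal to $Z\times_{H^\circ}Z$ is $Z\times_{G'}Z$, which is proper over $H^\circ$. Hence the diagonal is proper. Properness descends along $H^\circ\to S$. Finally, the stabilizers are affine and proper, so they are finite.
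\end{proof}

\section{Virtual classes}\label{s5}

Let $\fB'\subseteq\fB$ be a quasi-compact open substack containing the image of $Q$. By Theorem~\ref{iso}, it contains all stable Gieseker bundles. For a smooth, proper Deligne--Mumford stack $W$, the product $W\times\fB'$ is smooth, of finite type, and has affine stabilizers. By \cite{Kr}, its Chow group is a ring, which acts on the Chow groups of Deligne--Mumford stacks over it and restricts onto the Chow ring of any open substack.

Put
\[
h:=\frac1e\,c_1(Rp_*\F)\in A^1(\fB').
\]
On a fiber $\IP^{m-1}$ of the fibration in Theorem~\ref{iso}, the universal bundle is the exterior product of a fixed bundle with $\O(1)$. So $h$ restricts to the hyperplane class. Let $[Q]^{\vir}$ be the virtual class \cite{BF}, and define
\[
\zeta:=h^{m-1}\,\ctop(\N)^u\cap[Q]^{\vir}\in A_*(Q).
\]

\begin{Lem}\label{pull}
Let $W$ be a smooth, proper, connected Deligne--Mumford stack with $\dim W+\dim S\leq c$, and let $\alpha\in A^*(W\times\fB')$. Then
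\[
(1\times\epsilon)_*\big(\alpha\cap([W]\times\zeta)\big)
\]
is the unique class on $W\times S$ whose pullback to $W\times H^\circ$ is the pushforward of $\alpha\,h^{m-1}\cap[W\times Z]$.
\end{Lem}

\begin{proof}
The flat pullback of $\ctop(\N)^u\cap[Q]^{\vir}$ to $Q\times_SH^\circ$ is the image of the top Chern class localized by $\sigma$. This localized class is supported on $Z$ and may be computed on a neighborhood of $Z$. By Statement~2 of Theorem~\ref{iso}, the virtual class there is the fundamental class, and the localized class is $[Z]$. Since proper pushforward commutes with flat pullback, our class has the stated property.

For uniqueness, recall that pullback to the vector bundle $W\times H$ is injective. The cycles so obtained have dimension at least $\dim H-\dim S$. The complement of $W\times H^\circ$ has dimension less than $\dim W+\dim H-c$, which is at most $\dim H-\dim S$. By excision, restriction to $W\times H^\circ$ is injective in the dimensions concerned.
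\end{proof}

For $g\geq2$, let $[U]$ be the class of the closure in $U$ of the locus of stable bundles on smooth curves.

\begin{Thm}\label{main}
Let $\alpha\in A^*(\fB')$.
\begin{enumerate}
\item Suppose that all semistable sheaves of type $(r,e)$ are stable. If $\beta\in A^*(G)$ and $\alpha$ have the same pullback to $\fG$, then
\[
\pi_*(\beta\cap[G])=\epsilon_*(\alpha\cap\zeta).
\]
Every $\beta$ admits such an $\alpha$. The same holds with a factor $W$ as in Lemma~\ref{pull} added to each space.
\item Suppose that $g\geq2$, with $r$ and $e$ arbitrary subject to \eqref{big}. If $\beta$ is an operational class on $U$ having the same pullback to $\fG\cap\fB'$ as $\alpha$, then
\[
\pi_*(\beta\cap[U])=\epsilon_*(\alpha\cap\zeta).
\]
\end{enumerate}
\end{Thm}

\begin{proof}
In Statement~1, the map $Z\to G\times_SH^\circ$ is a $\IP^{m-1}$-fibration, so it pushes $h^{m-1}\cap[Z]$ forward to the fundamental class. By the projection formula, it pushes $\alpha h^{m-1}\cap[Z]$ forward to the pullback of $\beta\cap[G]$. Pushing on to $H^\circ$ gives the pullback of $\pi_*(\beta\cap[G])$, and Lemma~\ref{pull} concludes. The class $\alpha$ exists because $\fG$ is open in $\fB'$. A factor $W$ changes nothing.

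For Statement~2, let $U_0\subseteq U$ be the locus of stable bundles on smooth curves. Such bundles are dense in $\fB$, because $g\geq2$. Since $Z\to\fB$ is smooth, they are dense in $Z$. So the proper map $Z\to U\times_SH^\circ$ has its image in the closure of $U_0\times_SH^\circ$. The pushforward of $h^{m-1}\cap[Z]$ is a cycle of top dimension on this closure. It is thus determined by its restriction to $U_0\times_SH^\circ$, where $Z$ is a $\IP^{m-1}$-fibration. Hence it is the pullback of $[U]$, and we finish as before.
\end{proof}

\section{Localization}\label{s6}

\subsection{Fixed loci}

Let $\CC^*$ act on $\CC^v$ with general weights, and let $\tau$ be the equivariant parameter. The induced action on $Q$ changes $s$ but not $(Y,\F)$. So $Q\to\fB'$ factors through $[Q/\CC^*]$, and every class pulled back from $\fB'$ has a canonical equivariant lift.

The diagonal torus has finitely many fixed points and invariant curves on $\Gr$. So the components of the fixed locus of $Q$ have the usual description by finitely many decorated graphs $\Xi$. The component of $\Xi$ has a finite \'etale cover, of degree $a_\Xi$ say, by a product
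\[
M_\Xi=\prod_x\Mb_{g_x,n_x},\qquad\sum_xg_x\leq g.
\]
Over $M_\Xi$, the curve $Y$ is glued from pieces of two kinds. The first are the universal curves of the factors, on which $\F$ is constant. The second are constant rational curves with at most two special points, each with a constant map to $\Gr$. The map $\epsilon_\Xi\colon M_\Xi\to S$ is a composition of forgetful and gluing maps.

Let $R^*(M_\Xi)$ be the ring generated by the tautological rings of the factors. The theorem of Graber and Pandharipande \cite{GP} says that $[Q]^{\vir}$ is the sum of the pushforwards of the classes $[M_\Xi]/(a_\Xi\nu_\Xi)$, where $\nu_\Xi$ is the equivariant Euler class of the virtual normal bundle. The class $1/\nu_\Xi$ is a Laurent polynomial in $\tau$ whose coefficients are polynomials in Hodge and cotangent line classes. Put
\[
\eta_\Xi:=\frac{\big(h^{m-1}\ctop(\N)^u\big)|_{M_\Xi}}{a_\Xi\,\nu_\Xi}.
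\]
Then, for $W$ and $\alpha$ as in Lemma~\ref{pull},
\begin{equation}\label{loc}
(1\times\epsilon)_*\big(\alpha\cap([W]\times\zeta)\big)
=\sum_\Xi(1\times\epsilon_\Xi)_*\big[\alpha|_{W\times M_\Xi}\cdot\eta_\Xi\big]_{\tau^0}.
\end{equation}
Here the restrictions are equivariant, and the brackets denote the constant term.

\subsection{Tautological classes}

Let $\Gamma$ be a prestable graph with a degree attached to each vertex. Let $\fB_\Gamma$ be the stack of pairs $(Y,\F)$ with a contraction of the dual graph of $Y$ onto $\Gamma$, compatible with degrees. Denote by $j_\Gamma\colon\fB_\Gamma\to\fB$ the finite, unramified forgetful map, and by $p_x\colon Y_x\to\fB_\Gamma$ the curve at a vertex $x$.

Consider the monomials $\gamma$ on $Y_x$ in $c_1(\omega_{p_x})$, the Chern classes of $\F$, and divisor classes pulled back from $X$. A \emph{decoration} is a product of classes $p_{x*}\gamma$ and $q^*\gamma$, where $q$ is the section given by a marking or a half-edge. The \emph{tautological ring} of $\fB$ is generated by the pushforwards of decorations under the $j_\Gamma$. It is preserved by tensoring with $\psi^*\A$, so \eqref{big} is no restriction in what follows. By Grothendieck--Riemann--Roch, it contains $h$ and the Chern classes of $Rp_*(\F\ox\psi^*\mathcal L)$ for every invertible sheaf $\mathcal L$ on $X$.

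A class on $G$, or an operational class on $U$, is \emph{tautological} if its pullback to $\fG$ is the restriction of a tautological class. Examples are the polynomials in theta classes on $U$, and the Atiyah--Bott classes of the normalized universal bundle on $G$.

\begin{Thm}\label{taut}
In every rank, tautological classes push forward to tautological classes on $\Mb_{g,n}$. More precisely:
\begin{enumerate}
\item If all semistable sheaves of type $(r,e)$ are stable and $\beta$ is tautological on $G$, then $\pi_*(\beta\cap[G])\in R^*(\Mb_{g,n})$.
\item If $g\geq2$ and $\beta$ is tautological on $U$, then $\pi_*(\beta\cap[U])\in R^*(\Mb_{g,n})$, for every $e$.
\end{enumerate}
In both cases the pushforward is the finite sum \eqref{loc}, with $W$ a point and $\alpha$ any tautological extension of $\beta$.
\end{Thm}

\begin{proof}
The last assertion is Theorem~\ref{main}. The maps $\epsilon_{\Xi*}$ preserve tautological rings. So it suffices to show that the equivariant restriction to $M_\Xi$ of a tautological class lies in $R^*(M_\Xi)[\tau]$. This then applies to $\alpha$ and to the numerator of $\eta_\Xi$.

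Consider the pushforward of a decoration under $j_\Gamma$. Up to finite covers, the fiber product $\fB_\Gamma\times_\fB M_\Xi$ is a disjoint union of products $M'$ of moduli spaces of pointed stable curves, mapping to $M_\Xi$ by gluing. Its excess bundle is a sum of tensor products of tangent lines at nodes, whose Euler class is tautological. By the excess intersection formula, we need only check that the decoration restricts to $R^*(M')[\tau]$.

This can be done on each piece of the curve over $M'$. Recall from \cite{AC} that $H^1(\Mb_{g',n'})=0$ and that $H^2(\Mb_{g',n'})$ is tautological. Hence every divisor class on a product of these spaces is tautological. A piece of the first kind is itself such a product, and the Chern classes of $\F$ on it lie in $\mathbb Q[\tau]$. So $\gamma$ is tautological there, and so are its pushforward and its pullbacks along the sections.

On a piece of the second kind, the Chern classes of $\F$ come from a fixed $\IP^1$. The divisor classes are sums of classes from $\IP^1$ and divisor classes from $M'$. The same conclusion follows.
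\end{proof}

\subsection{Motives}

We write $\mathfrak h$ for the Chow motive, with rational coefficients, of a smooth, proper Deligne--Mumford stack.

\begin{Thm}\label{mot}
Suppose that all semistable sheaves of type $(r,e)$ are stable. Then $\mathfrak h(G)$ is a direct summand of a finite sum of motives
\[
\mathfrak h\Big(\prod_x\Mb_{g_x,n_x}\Big)(-j),\qquad j\geq0,\quad\sum_xg_x\leq g.
\]
In particular, $H^i(G)=0$ for $i=1,3,5,7,9$.
\end{Thm}

\begin{proof}
Take $c\geq\dim S+2\dim G$. Pull the class $\Delta$ of the diagonal back to $G\times\fG$, and extend it to $\delta\in A^{\dim G}(G\times\fB')$. We apply Theorem~\ref{main} to each connected component of $W:=G\times G$, with
\[
\beta:=\Delta_{13}\Delta_{23},\qquad\alpha:=\delta_{13}\delta_{23},
\]
and push forward to $W$. The pushforward of $\beta$ is $\Delta$. By \eqref{loc},
\[
\Delta=\sum_\Xi\mathrm{pr}_{12*}\big[\delta^\Xi_{13}\,\delta^\Xi_{23}\,\eta_\Xi\big]_{\tau^0},
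\]
where $\delta^\Xi$ is the equivariant restriction of $\delta$ to $G\times M_\Xi$.

Write
\[
\delta^\Xi=\sum_{j\geq0}\delta_{\Xi,j}\,\tau^j,\qquad\delta_{\Xi,j}\in A^{\dim G-j}(G\times M_\Xi).
\]
Then $\delta_{\Xi,j}$ is a morphism $\mathfrak h(G)\to\mathfrak h(M_\Xi)(-j)$. Let $\delta'_{\Xi,j}$ be the transpose of the coefficient of $\tau^{-j}$ in $\delta^\Xi\eta_\Xi$. By homogeneity, it is a morphism in the opposite direction. The formula for $\Delta$ now reads
\[
\mathrm{id}_{\mathfrak h(G)}=\sum_{\Xi,j}\delta'_{\Xi,j}\circ\delta_{\Xi,j},
\]
which proves the first assertion.

It follows that $H^i(G)$ injects into a sum of groups $H^{i-2j}(M_\Xi)$ with $j\geq0$. The odd cohomology of every $\Mb_{g',n'}$ vanishes in degrees at most 9, by \cite{AC} and \cite{BFP}. The K\"unneth formula gives the second assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} L. \'Alvarez-C\'onsul and A. King, \emph{A functorial construction of moduli of sheaves}, Invent. Math. 168 (2007).

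\bibitem{AC} E. Arbarello and M. Cornalba, \emph{Calculating cohomology groups of moduli spaces of curves via algebraic geometry}, Publ. Math. IH\'ES 88 (1998).

\bibitem{BMP} Y. Bae, S. Molcho and A. Pixton, \emph{Fourier transforms and Abel--Jacobi theory}, preprint, 2025.

\bibitem{BF} K. Behrend and B. Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).

\bibitem{BFP} J. Bergstr\"om, C. Faber and S. Payne, \emph{Polynomial point counts and odd cohomology vanishing on moduli spaces of stable curves}, Ann. of Math. 199 (2024).

\bibitem{BDW} A. Bertram, G. Daskalopoulos and R. Wentworth, \emph{Gromov invariants for holomorphic maps from Riemann surfaces to Grassmannians}, J. Amer. Math. Soc. 9 (1996).

\bibitem{C} L. Caporaso, \emph{A compactification of the universal Picard variety over the moduli space of stable curves}, J. Amer. Math. Soc. 7 (1994).

\bibitem{E} E. Esteves, \emph{Separation properties of theta functions}, Duke Math. J. 98 (1999).

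\bibitem{EP} E. Esteves and M. Pacini, \emph{Semistable modifications of families of curves and compactified Jacobians}, Ark. Mat. 54 (2016).

\bibitem{F} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).

\bibitem{FTT} E. Frenkel, C. Teleman and A. J. Tolland, \emph{Gromov--Witten gauge theory}, Adv. Math. 288 (2016).

\bibitem{Gi} D. Gieseker, \emph{A degeneration of the moduli space of stable bundles}, J. Differential Geom. 19 (1984).

\bibitem{GP} T. Graber and R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem{HH} D. Halpern-Leistner and A. Fernandez Herrero, \emph{Quantum operations on the ring of symmetric functions}, preprint.

\bibitem{JK} L. Jeffrey and F. Kirwan, \emph{Intersection theory on moduli spaces of holomorphic bundles of arbitrary rank on a Riemann surface}, Ann. of Math. 148 (1998).

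\bibitem{Kn} F. Knudsen, \emph{The projectivity of the moduli space of stable curves, II}, Math. Scand. 52 (1983).

\bibitem{Kr} A. Kresch, \emph{Cycle groups for Artin stacks}, Invent. Math. 138 (1999).

\bibitem{Ma} A. Marian, \emph{On the intersection theory of Quot schemes and moduli of bundles with sections}, J. Reine Angew. Math. 610 (2007).

\bibitem{MO} A. Marian and D. Oprea, \emph{Counts of maps to Grassmannians and intersections on the moduli space of bundles}, J. Differential Geom. 76 (2007).

\bibitem{NS} D. S. Nagaraj and C. S. Seshadri, \emph{Degenerations of the moduli spaces of vector bund
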